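# Averaged Betti numbers and the Kalai–Meshulam fractional Helly conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalai and Meshulam conjectured that polynomial growth of Betti numbers implies the fractional Helly property. They gave a geometric form, for intersections of sets in $\mathbb R^d$, and a combinatorial form, for induced subcomplexes of a simplicial complex. We settle both for every $d\ge1$.

The geometric conjecture is true. It suffices to bound, on average, the Betti numbers of intersections of at most $d$ sets, and the resulting constant is asymptotically optimal at low density.

The combinatorial conjecture is false, even for arbitrarily slow unbounded growth, and so is its Euler characteristic version. Its hypothesis does force a face of size $\Omega(\sqrt n)$.

## 1. Introduction

Fix a field $\mathbb F$. Write $b_q(Y)=\dim H_q(Y;\mathbb F)$ for the unreduced singular Betti numbers, so that $b_q(\emptyset)=0$. For a finite simplicial complex $K$:

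- $f_q(K)$ is the number of $q$-dimensional faces;
- $K[W]$ is the subcomplex induced on the vertex set $W$;
- $\tilde b(K)$ is the sum of the reduced Betti numbers;
- $\chi(K)=\sum_{q\ge0}(-1)^qf_q(K)$.

The fractional Helly theorem of Katchalski and Liu [14] concerns $n$ convex sets in $\mathbb R^d$. If at least $\alpha\binom n{d+1}$ of their $(d+1)$-tuples intersect, then some point lies in $\beta n$ of the sets, where $\beta=\beta(\alpha,d)>0$. As part of a proposed theory of homological VC-dimension, Kalai and Meshulam made two conjectures extending this theorem [13, Conjectures 6 and 7].

**Conjecture I** ([3, Conjecture 2.6], [2, Conjecture 1]). *Consider families of sets in $\mathbb R^d$ in which every intersection of $m$ members has Betti numbers at most $\Psi(m)$, for a fixed polynomial $\Psi$. The fractional Helly theorem for $(d+1)$-tuples holds for these families, with $\beta=\beta(\alpha,d,\Psi)>0$.*

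The polynomial has degree $d+1$ in [3] and degree $d$ in [2].

**Conjecture II** ([3, Conjecture 2.5]). *Let $K$ have $n$ vertices and satisfy $\tilde b(K[W])\le\gamma|W|^d$ for all nonempty $W$. If $f_d(K)\ge\alpha\binom n{d+1}$, then $K$ has a face with at least $\beta n$ vertices, where $\beta=\beta(\alpha,d,\gamma)>0$.*

They further conjectured that Conjecture II holds with $|\chi|$ in place of $\tilde b$ [3].

### Previous results

For convex sets the optimal constant is $\beta=1-(1-\alpha)^{1/(d+1)}$, by Kalai [12] and Eckhoff [5]. Extensions under homological *vanishing* conditions are due to Alon, Kalai, Matoušek and Meshulam [1], to Hell [9], and, in optimal colorful form, to McGinnis [16]. Matoušek [15] treated families of bounded VC-dimension.

Conjecture I was known in two cases.

- Goaoc, Holmsen and Patáková [8] proved it for bounded $\Psi$, building on Patáková [20] and on Holmsen and Lee [10, 11].
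- Avvakumov, Bin and Goaoc [2] extended this in 2026 to unbounded $\Psi$ of sufficiently slow growth.

Both results restrict intersections of arbitrarily many members, and their constants come from Ramsey-type arguments.

Concerning Conjecture II, the case $d=0$ for independence complexes of graphs follows from work of Chudnovsky, Scott, Seymour and Spirkl [4] and of Scott and Seymour [21].

### New results

Say that a space $X$ has *dimension at most $d$* if it is Hausdorff and every compact subset has covering dimension at most $d$. Examples are $\mathbb R^d$, topological $d$-manifolds and $d$-dimensional simplicial complexes.

For subsets $A_1,\dots,A_n$ of $X$, define the averaged Betti numbers
$$a_q(m)=\frac1{n^m}\sum_{(i_1,\dots,i_m)\in[n]^m}b_q(A_{i_1}\cap\dots\cap A_{i_m}),\qquad a_q(0)=b_q(X).$$

**Theorem 1.** *Let $A_1,\dots,A_n$, with $n\ge d+1$, be arbitrary subsets of a space $X$ of dimension at most $d$. Suppose that at least $\alpha\binom n{d+1}$ of the $(d+1)$-element subfamilies intersect, where $\alpha>0$, and that no point lies in more than $\beta n$ of the sets. Then*
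$$\alpha\le\sum_{q=0}^d\binom{d+1}{q+1}\beta^{q+1}a_q(d-q).$$

**Corollary 2.** *In this setting, suppose that $a_q(d-q)\le B$ for $0\le q\le d$. Then some point lies in at least*
$$\Big((1+\alpha/B)^{1/(d+1)}-1\Big)n$$
*of the sets. In particular, Conjecture I holds, for every function $\Psi:\mathbb N\to\mathbb N$, polynomial or not.*

Nothing is assumed about intersections of more than $d$ sets, and the sets need not be open, closed or tame. For integer $B\ge1$, the constant is asymptotically optimal as $\alpha\to0$ (Section 3).

**Theorem 3.** *Let $\psi:\{1,2,\dots\}\to[0,\infty)$ tend to infinity, and let $k\ge1$ and $\varepsilon>0$. There is a simplicial complex $K$ on $n\ge k$ vertices such that:*

1. *every set of at most $k$ vertices is a face;*
2. *$\tilde b(K[W])\le\psi(|W|)$ for every nonempty $W$, over every field;*
3. *$\chi(K[W])\in\{0,1\}$ for every $W$;*
4. *every face has at most $\varepsilon n$ vertices.*

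Take $k=d+1$. With $\psi(m)=\gamma m^d$, the theorem shows that Conjecture II fails for every $d\ge1$ and $\gamma>0$, even when $\alpha=1$. By item 3, the Euler characteristic version fails for every $d\ge0$ and $\gamma\ge1$.

A weaker conclusion does hold, even under an averaged hypothesis.

**Theorem 4.** *Let $d\ge0$, and let $K$ have $n$ vertices and largest face of size $D$. Suppose that for each $1\le m\le n$, the average of $\chi(K[W])$ over all $m$-sets $W$ has absolute value at most $\gamma m^d$. Then*
$$f_d(K)\le2(\gamma\,d!+2)\,D^2n^d.$$
*Thus $f_d(K)\ge\alpha\binom n{d+1}$ forces $D=\Omega(\sqrt n)$. For any fixed $0<\alpha<1$ and $\gamma\ge1$, the exponent $1/2$ cannot be replaced by a number larger than $\log_63=0.613\ldots$*

Since $|\chi|\le\tilde b+1$, the lower bound applies under the hypothesis of Conjecture II.

### Method

The starting point is Goff's approach to the multiplicity conjecture [7, Section 2]. He averages Betti numbers over all induced subcomplexes of a given size. He then combines the averaged Euler–Poincaré formula with the vanishing of high-dimensional homology to express a face number linearly in these averages.

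Theorem 4 uses his averaged formula directly. Theorem 1 carries out the same plan for set systems. There we replace the alternating identity by an exact complex, so that only one antidiagonal of averages appears, with positive coefficients.

The complex is built from generic linear forms, as in the theory of face rings and in Kalai's proof [12]. The same antidiagonal appears, as a vanishing condition, in Montejano's topological Helly theorem [17]. Theorem 3 uses Gale's evenly distributed vector configurations [6]. The use of Markov's inequality and of iterated composition comes from Nisan and Szegedy [18].

## 2. A colorful inequality

Let $\Gamma=\{0,\dots,d\}$, and let $N$ be the disjoint union of finite sets $N_c$, $c\in\Gamma$. Let $(A_i)_{i\in N}$ be subsets of $X$. For $S\subseteq\Gamma$, put $N_S=\prod_{c\in S}N_c$. We regard a tuple $I\in N_S$ as a subset of $N$. For $I\subseteq N$, write $A_I=\bigcap_{i\in I}A_i$, with $A_\emptyset=X$.

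**Theorem 5.** *Let $X$ have dimension at most $d$. Let $r_0,\dots,r_d$ be positive integers such that, for each $c$, no point lies in $A_i$ for more than $r_c$ indices $i\in N_c$. Then*
$$\#\{I\in N_\Gamma:A_I\ne\emptyset\}\le\sum_{\emptyset\ne T\subseteq\Gamma}\Big(\prod_{c\in T}r_c\Big)\sum_{I\in N_{\Gamma\setminus T}}b_{|T|-1}(A_I).\tag{1}$$

The dimension of $X$ enters only through the following lemma. Below, $C_*$ denotes singular chains of a space, or simplicial chains of a complex.

**Lemma 6.** *Let $X$ have dimension at most $d$, and let $\Sigma$ be a finite set of singular simplices of $X$, closed under taking faces. There are a finite simplicial complex $Z$ with $\dim Z\le d$, subcomplexes $(P_i)_{i\in N}$, and an augmentation-preserving chain map $\varphi:\operatorname{span}\Sigma\to C_*(Z)$ such that:*

*(a) if the image of $\sigma\in\Sigma$ lies in $A_i$, then $\varphi(\sigma)\in C_*(P_i)$;*

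*(b) if the $P_i$, $i\in J$, have a common vertex, then $A_J\ne\emptyset$.*

*Proof.* Let $Y$ be the finite $\Delta$-complex with one cell for each member of $\Sigma$. Its chain complex is $\operatorname{span}\Sigma$, and the members of $\Sigma$ define a continuous map $f:Y\to X$. Let $Y_i$ be the subcomplex formed by those $\sigma$ whose image lies in $A_i$. The sets $Q=f(Y)$ and $Q_i=f(Y_i)\subseteq A_i$ are compact.

For $x\in Q$, the set
$$O_x=Q\setminus\bigcup_{i:\,x\notin Q_i}Q_i$$
is an open neighborhood of $x$ in $Q$. Choose a finite open cover $\mathcal U$ of $Q$ that refines $\{O_x\}$ and covers each point at most $d+1$ times. Let $Z$ be its nerve, so $\dim Z\le d$.

By the Lebesgue number lemma, a sufficiently fine iterated barycentric subdivision $Y'$ of $Y$ is a simplicial complex in which $f$ maps the closed star of each vertex $v$ into some member $g(v)\in\mathcal U$. Then $g:Y'\to Z$ is a simplicial map. Let $P_i$ be the image under $g$ of the subdivided $Y_i$. Let $\varphi$ be the subdivision chain map followed by $g_\#$. It preserves augmentation and satisfies (a).

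Suppose that $O\in\mathcal U$ is a vertex of $P_i$ for every $i\in J$. Then $O$ meets $Q_i$ for every $i\in J$. Choose $x$ with $O\subseteq O_x$. By the definition of $O_x$, we have $x\in Q_i\subseteq A_i$ for all $i\in J$. This proves (b). ∎

*Proof of Theorem 5.* Extending the field does not change Betti numbers, so assume that $\mathbb F$ is infinite. We may also assume that the right side of (1) is finite.

**Step 1: an exact complex.** Let $E_c$ be the vector space with basis $(e_i)_{i\in N_c}$, and let $R_c=\mathbb F^{r_c}$. Choose distinct elements $t_i\in\mathbb F$ and define
$$\theta_c:E_c\to R_c,\qquad \theta_c(e_i)=(1,t_i,\dots,t_i^{r_c-1}).$$
By the Vandermonde determinant, $\theta_c$ is injective on the span of any $r_c$ or fewer basis vectors.

Regard $E_c\to R_c$ as a cochain complex in degrees $0$ and $1$. Let $(M^\bullet,\theta)$ be the tensor product of these $d+1$ complexes. Writing $e_I=\bigotimes_{i\in I}e_i$ and $R_T=\bigotimes_{c\in T}R_c$, we have
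$$M^j=\bigoplus_{|T|=j}\ \bigoplus_{I\in N_{\Gamma\setminus T}}e_I\otimes R_T .$$

For $U\subseteq N$, let $M^\bullet(U)$ be the subcomplex formed by the summands with $I\subseteq U$. It is the tensor product of the complexes
$$\operatorname{span}\{e_i:i\in U\cap N_c\}\longrightarrow R_c .$$
If $|U\cap N_c|\le r_c$ for all $c$, each factor has cohomology only in degree $1$. For such $U$, the Künneth formula gives
$$H^j(M^\bullet(U))=0\qquad(0\le j\le d).\tag{2}$$

**Step 2: a double complex.** For a singular simplex $\sigma$, let $U(\sigma)$ be the set of indices $i$ such that $A_i$ contains the image of $\sigma$. Define a subspace of $C_q(X)\otimes M^j$ by
$$D^j_q=\bigoplus_{\dim\sigma=q}\sigma\otimes M^j(U(\sigma))=\bigoplus_{|T|=j}\ \bigoplus_{I\in N_{\Gamma\setminus T}}C_q(A_I)\otimes e_I\otimes R_T .$$
The first description shows that $\theta$ maps $D^j_q$ to $D^{j+1}_q$. The second shows that $\partial$ maps $D^j_q$ to $D^j_{q-1}$. These operators commute, because they act on different tensor factors. The second description also gives
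$$h_m:=\dim H_m(D^{m+1}_\bullet,\partial)=\sum_{|T|=m+1}\Big(\prod_{c\in T}r_c\Big)\sum_{I\in N_{\Gamma\setminus T}}b_m(A_I).$$
So the right side of (1) is $h_0+\dots+h_d$.

The augmentation, which sends each point to $1$, induces a map $\eta:D^0_0\to M^0$. Its image is spanned by the $e_I$ with $I\in N_\Gamma$ and $A_I\neq\emptyset$.

**Step 3: counting obstructions.** For $0\le m\le d+1$, let $L_m$ be the vector space of sequences $(z_0,\dots,z_m)$ such that
$$z_j\in D^j_j\quad(0\le j\le m),\qquad \theta z_j=\partial z_{j+1}\quad(0\le j<m).$$
Let $V_m\subseteq M^0$ be the image of $L_m$ under $(z_0,\dots,z_m)\mapsto\eta z_0$. Then $V_0\supseteq\dots\supseteq V_{d+1}$, and $\dim V_0$ is the left side of (1).

Let $m\le d$ and $(z_0,\dots,z_m)\in L_m$. Then $\theta z_m$ is a $\partial$-cycle. This is automatic for $m=0$, and for $m>0$ we have
$$\partial\theta z_m=\theta\partial z_m=\theta^2z_{m-1}=0.$$
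Its homology class defines a linear map $L_m\to H_m(D^{m+1}_\bullet,\partial)$. The kernel consists exactly of the sequences that extend to an element of $L_{m+1}$. This kernel has codimension at most $h_m$ in $L_m$, and its image in $V_m$ is $V_{m+1}$. Hence
$$\dim V_m-\dim V_{m+1}\le h_m .$$
Summing over $m$ proves (1), provided that $V_{d+1}=0$.

**Step 4: $V_{d+1}=0$.** Let $(z_0,\dots,z_{d+1})\in L_{d+1}$. Apply Lemma 6 to the singular simplices occurring in the $z_j$, together with all their faces.

Define $\bar D^j_q$ as in Step 2, using simplicial chains of $Z$ and the subcomplexes $P_i$. By Lemma 6(b), each simplex of $Z$ lies in $P_i$ for at most $r_c$ indices $i\in N_c$. Hence (2) shows that, for every $q$, the complex $(\bar D^\bullet_q,\theta)$ is exact in degrees $0,\dots,d$.

By Lemma 6(a), the elements $\bar z_j=(\varphi\otimes1)z_j$ lie in $\bar D^j_j$. They satisfy $\theta\bar z_j=\partial\bar z_{j+1}$ and $\eta\bar z_0=\eta z_0$.

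Put $\bar D^{-1}_\bullet=0$. We show by descending induction on $j$ that
$$\bar z_j=\theta u_j+\partial v_j\qquad\text{for some }u_j\in\bar D^{j-1}_j,\ v_j\in\bar D^j_{j+1}.\tag{3}$$
For $j=d+1$ this holds because $\dim Z\le d$ forces $\bar z_{d+1}=0$. Suppose it holds for $j+1$, where $0\le j\le d$. Then
$$\theta\bar z_j=\partial\bar z_{j+1}=\theta\,\partial u_{j+1}.$$
By exactness, $\bar z_j-\partial u_{j+1}=\theta u_j$ for some $u_j$. This is (3) with $v_j=u_{j+1}$.

For $j=0$, (3) says that $\bar z_0=\partial v_0$. The augmentation vanishes on boundaries, so $\eta z_0=\eta\bar z_0=0$. ∎

## 3. Proof of Conjecture I

*Proof of Theorem 1.* Apply Theorem 5 to $d+1$ copies of the family, with $r_c=\lfloor\beta n\rfloor$. This integer is positive because some $A_i$ is nonempty. After division by $n^{d+1}$, the right side of (1) is at most
$$\sum_{q=0}^d\binom{d+1}{q+1}\beta^{q+1}a_q(d-q).$$

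The left side becomes the probability that $d+1$ independent uniformly chosen members intersect. Conditional on exactly $s$ distinct indices being chosen, these indices form a uniform $s$-subset of $[n]$. Such a subset can be sampled as a random subset of a uniform $(d+1)$-subset. It is therefore intersecting with probability at least $\alpha$. ∎

*Proof of Corollary 2.* Let $\beta n$ be the largest number of the sets with a common point. Theorem 1 gives
$$\alpha\le B\big((1+\beta)^{d+1}-1\big),$$
which is the stated bound. For Conjecture I, take $B=1+\max_{m\le d}\Psi(m)$. The added $1$ covers the convention in which $\Psi$ bounds reduced Betti numbers. ∎

**Sharpness.** Fix integers $d,B\ge1$ and a number $0<\beta<1/B$. For large $n$, put $r=\lfloor\beta n\rfloor$. Choose disjoint $r$-element sets $J_1,\dots,J_B\subseteq[n]$ and open balls $O_1,\dots,O_B\subset\mathbb R^d$ with disjoint closures. For each ball, choose hyperplanes in general position, indexed by $[n]$, whose $d$-fold intersection points all lie in that ball.

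Define $A_i\subseteq\bigcup_tO_t$ as follows. Its part in $O_t$ is the whole ball if $i\in J_t$, and is the section by the $i$th hyperplane otherwise.

Every intersection of the $A_i$ has at most $B$ components, all convex, so the hypothesis of Corollary 2 holds. No point lies in more than $r+d$ sets. A $(d+1)$-tuple intersects exactly when it contains an index from $\bigcup_t J_t$. So the proportion of intersecting tuples tends to $1-(1-B\beta)^{d+1}$.

For $0<\alpha<1$, the best possible constant $\beta^*$ in Corollary 2 therefore satisfies
$$(1+\alpha/B)^{1/(d+1)}-1\ \le\ \beta^*\ \le\ \frac{1-(1-\alpha)^{1/(d+1)}}B .$$
Both bounds equal $\dfrac{\alpha}{(d+1)B}+O(\alpha^2)$.

Hyperplanes in general position also show that $(d+1)$-tuples cannot be replaced by $d$-tuples.

## 4. Disproof of Conjecture II

We repeatedly substitute a complex $G_s$ for each vertex. Each substitution shrinks the relative size of the largest face by a constant factor. It creates an amount of homology bounded independently of $s$, and it does so only on sets of more than $s$ vertices.

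**Lemma 7.** *For every even $s\ge2$ there is a complex $G_s$ on $3s$ vertices such that:*

*(a) every set of at most $s$ vertices is a face;*

*(b) every face has at most $2s$ vertices;*

*(c) every nonempty induced subcomplex is contractible or homotopy equivalent to $S^{s-1}$.*

*In particular, $\chi(G_s[W])\in\{0,1\}$ for all $W$.*

*Proof.* Let $\mathcal P\cong\mathbb R^s$ be the space of real polynomials of degree less than $s$. Let $G_s$ be the nerve of the open half-spaces
$$H_i=\{p\in\mathcal P:(-1)^ip(i)>0\},\qquad 1\le i\le3s .$$
Interpolation gives (a).

For (b), suppose that $p\in H_{i_1}\cap\dots\cap H_{i_m}$ with $i_1<\dots<i_m$. Whenever $i_{j+1}-i_j=1$, the nonzero polynomial $p$ has a root strictly between these two integers. So at most $s-1$ of the gaps equal $1$, and
$$3s-1\ge i_m-i_1\ge2(m-1)-(s-1).$$
This gives $m\le2s$.

For (c), we may assume $|W|>s$ by (a). By the nerve theorem, $G_s[W]$ is homotopy equivalent to $\bigcup_{i\in W}H_i=\mathcal P\setminus\Lambda$, where
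$$\Lambda=\{p:(-1)^ip(i)\le0\text{ for all }i\in W\}$$
is a convex cone. If $\Lambda=\{0\}$, its complement is homotopy equivalent to $S^{s-1}$.

Otherwise choose $0\ne p\in\Lambda$. Then $-p\notin\Lambda$, since $p$ cannot vanish on all of $W$. If $(1-t)x-tp\in\Lambda$ for some $0\le t<1$, then adding $tp$ and rescaling gives $x\in\Lambda$. Hence $\mathcal P\setminus\Lambda$ is star-shaped about $-p$, and so is contractible.

The last assertion holds because $s-1$ is odd. ∎

For complexes $K$ and $G$, let $\pi:V(K)\times V(G)\to V(K)$ be the projection. For a subset $W$ of the product, put $W_v=\{w:(v,w)\in W\}$. The *lexicographic product* $K\circ G$ has vertex set $V(K)\times V(G)$. Its faces are the sets $\sigma$ such that $\pi(\sigma)\in K$ and $\sigma_v\in G$ for all $v$. The number of vertices and the size of the largest face are both multiplicative under this product.

**Lemma 8.** *Let $L=K\circ G$, where $K$ has $n$ vertices, and let $W\subseteq V(L)$ be nonempty.*

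*(a) If every $W_v$ is a face of $G$, then $L[W]\simeq K[\pi W]$.*

*(b) If $\sum_qb_q(G[U])\le2$ for all $U$, then $\tilde b(L[W])\le3^n$.*

*(c) If all induced subcomplexes of $K$ and of $G$ have Euler characteristic $0$ or $1$, then so does $L[W]$.*

*Proof.* (a) Here a set $\sigma\subseteq W$ is a face exactly when $\pi\sigma\in K$. Choose a section $\iota:\pi W\to W$ of $\pi$. Both maps are simplicial, and $\pi\iota$ is the identity. Since $\sigma\cup\iota\pi\sigma$ is a face for every face $\sigma$, the map $\iota\pi$ is homotopic to the identity.

(b) Filter the augmented chain complex of $L[W]$ by $|\pi\sigma|$. The associated graded complex is a direct sum over $F\in K[\pi W]$, where the summand for $F$ is spanned by the faces with $\pi\sigma=F$. Its differential deletes a vertex only when the fiber containing that vertex remains nonempty.

Up to signs and a degree shift, this summand is therefore the tensor product of the unaugmented chain complexes $C_*(G[W_v])$, $v\in F$. Its homology has total dimension at most $2^{|F|}$. The homology of a finite filtered complex has dimension at most that of the homology of its associated graded complex. Hence $\tilde b(L[W])\le\sum_F2^{|F|}\le3^n$.

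(c) Grouping the nonempty faces by their projections gives
$$\chi(L[W])=-\sum_{\emptyset\ne F\in K}\ \prod_{v\in F}\ \sum_{\emptyset\ne\tau\in G[W_v]}(-1)^{|\tau|}=\sum_{\emptyset\ne F\in K}(-1)^{|F|-1}\prod_{v\in F}\chi(G[W_v]).$$
This equals $\chi(K[U])$ for $U=\{v:\chi(G[W_v])=1\}$. ∎

*Proof of Theorem 3.* Replacing $\psi(m)$ by $\inf_{m'\ge m}\psi(m')$, we may assume that $\psi$ is nondecreasing. We construct complexes $K_j$ on $n_j$ vertices that satisfy items 1–3 and have no face larger than $(2/3)^jn_j$.

Let $K_0$ be a single vertex. Given $K_j$, choose an even $s\ge k$ with $\psi(s)\ge3^{n_j}$, and put
$$K_{j+1}=K_j\circ G_s .$$
Item 1 follows from Lemma 7(a), item 3 from Lemma 8(c), and the bound on faces from Lemma 7(b).

For item 2, let $W$ be nonempty. If $|W|\le s$, every fiber $W_v$ is a face of $G_s$. Lemma 8(a) then gives
$$\tilde b(K_{j+1}[W])=\tilde b(K_j[\pi W])\le\psi(|\pi W|)\le\psi(|W|).$$
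If $|W|>s$, Lemmas 7(c) and 8(b) give
$$\tilde b(K_{j+1}[W])\le3^{n_j}\le\psi(s)\le\psi(|W|).$$

Finally, take $K=K_j$ with $j\ge1$ and $(2/3)^j\le\varepsilon$. ∎

## 5. The square-root bound

We use A. A. Markov's inequality: a real polynomial $R$ of degree at most $D$ satisfies
$$\max_{[0,n]}|R'|\le\frac{2D^2}{n}\max_{[0,n]}|R|.$$

*Proof of Theorem 4.* Let $\bar\chi(m)$ be the average of $\chi(K[W])$ over all $m$-sets $W$. A given $k$-set lies in a proportion $\binom mk/\binom nk$ of them. This gives the averaged Euler–Poincaré formula of [7, Section 2]:
$$\bar\chi(m)=\sum_{k=1}^D(-1)^{k-1}f_{k-1}(K)\frac{\binom mk}{\binom nk}.$$

For $0\le t\le n$, let $\xi$ be a binomial random variable with parameters $n$ and $t/n$. Since $\mathbb E\binom\xi k=\binom nk(t/n)^k$, we get
$$g(t):=\mathbb E\,\bar\chi(\xi)=\sum_{k=1}^D(-1)^{k-1}c_kt^k,\qquad c_k=\frac{f_{k-1}(K)}{n^k}\le\frac1{k!}.$$
In particular, $\sum_kc_k<2$.

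Let $S(d,j)$ denote the Stirling numbers of the second kind. A $d$-set has at most $d!$ partitions, so for $t\ge1$,
$$\mathbb E\,\xi^d\le\sum_jS(d,j)\,t^j\le d!\,t^d .$$
Hence $|g(t)|\le\gamma\,d!\,t^d$ on $[1,n]$.

Consider the polynomial
$$R(t)=\sum_{k=\max(d,1)}^D(-1)^{k-1}c_kt^{k-d}.$$
On $[0,1]$ we have $|R|\le2$. On $[1,n]$ we have
$$|R(t)|\le t^{-d}\Big(|g(t)|+\sum_{1\le k<d}c_kt^k\Big)\le\gamma\,d!+2 .$$
Markov's inequality now yields
$$\frac{f_d(K)}{n^{d+1}}=|R'(0)|\le\frac{2D^2}n(\gamma\,d!+2),$$
which is the claimed bound.

For the last assertion, let $P$ be the six-vertex triangulation of $\mathbb{RP}^2$. Its graph is complete and it has ten triangles. Each vertex lies in five triangles and each edge in two. The Euler characteristics of its induced subcomplexes are therefore as follows.

| Number of vertices | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| $\chi$ | $0$ | $1$ | $1$ | $0$ or $1$ | $4-6+2=0$ | $5-10+5=0$ | $1$ |

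The function $W\mapsto\chi(P[W])$ is Kushilevitz's Boolean function, recorded in [19].

Let $P_j$ be the $j$-fold lexicographic power of $P$, and let $\Delta$ be the simplex on $\ell$ vertices. The complex $\Delta\circ P_j$ has $n=\ell\,6^j$ vertices and largest face of size $D=\ell\,3^j$. By Lemma 8(c), all its induced subcomplexes have Euler characteristic $0$ or $1$.

Any $d+1$ vertices in distinct fibers over $\Delta$ form a face. So the proportion of $(d+1)$-sets that are faces is at least $1-\binom{d+1}2/\ell$. Fix $\ell$ so that this is at least $\alpha$, and let $j\to\infty$. Then $D=O(n^{\log_63})$. ∎

## 6. What remains open

1. Theorem 3 needs $\psi\to\infty$. It does not decide the Betti number form of Conjecture II for general complexes when $d=0$.
2. The results of [2, 8] also apply to spaces with a forbidden homological minor, and need only low-dimensional Betti numbers. We do not settle the extension of Conjecture I to that setting, which was proposed in [8].
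3. The best exponent in Theorem 4 lies between $1/2$ and $\log_63$. We do not determine it.
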